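\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\E{{\bf E}}
\def\Pr{{\bf P}}
\def\O{\mathcal O}
\def\W{\mathcal W}
\def\G{\Gamma}
\def\ep{\epsilon}
\def\s{\sigma}
\def\Aut{{\rm Aut}}
\def\Alt{{\rm Alt}}
\def\Sym{{\rm Sym}}

\title{{\bf Full monodromy of spin Hurwitz spaces in large degree}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study alternating covers of degree $d\to\infty$ with arbitrary odd ramification profiles. If the genus of the base or the amount of branching exceeds a constant independent of $d$, the monodromy of the Hurwitz space acts on almost all covers through a group containing the product of two full alternating groups, one for each spin parity. Full monodromy was proved by Dunfield--Thurston and Roberts--Venkatesh when the covering group is fixed and the genus or the number of branch points grows. We give applications to Galois orbits of covers and to random 3-manifolds of fixed Heegaard genus.
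\end{abstract}

\section{Introduction}

Hurwitz numbers count ramified covers of a curve, and spin Hurwitz numbers count those with odd ramification together with a sign. Both arise in Gromov--Witten theory, and J.~Lee \cite{L} related their generating functions by a square root. The signed count is well defined because the sign does not change when the branch points move. This paper asks whether the set of covers carries any further structure that is preserved in this way. In other words, we ask for the Galois group of the Hurwitz problem.

Let $\rho^1,\dots,\rho^r$ be partitions of $d$ into odd parts, none equal to $(1^d)$. A possibly disconnected cover $f:C\to\P^1$ with these profiles over $r$ given points has even ramification divisor $R_f$, so it carries the theta characteristic $N_f=f^*\O(-1)\otimes\O_C(\frac12R_f)$. The Hurwitz number and the spin Hurwitz number are
$$
H=\sum_f\frac1{|\Aut(f)|},\qquad H^{\rm spin}=\sum_f\frac{(-1)^{h^0(N_f)}}{|\Aut(f)|}.
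$$

We also allow a base of genus $h$, and $r=0$. Put $G=A_d$. A \emph{type} is a choice of conjugacy classes $C_i$ of $G$ with cycle types $\rho^i$. There is only one type if each $\rho^i$ has a repeated part. Let
$$
X=\Big\{(a_1,b_1,\dots,a_h,b_h,\s_1,\dots,\s_r)\in G^{2h}\times\prod C_i\ :\ \prod[a_i,b_i]\prod\s_i=1\Big\}.
$$
The covers of this type are the tuples in $X$ up to conjugation in $S_d$. We measure proportions of covers with the weights $1/|\Aut(f)|$, that is, with the uniform measure on $X$.

Lift the entries of a tuple to the Schur double cover $\tilde G$ of $G$, choosing the lift of odd order for each $\s_i$. The product $\prod[a_i,b_i]\prod\s_i$ becomes a central element $\ep=\pm1$, called the lifting invariant. For covers of $\P^1$, Serre \cite{Se} proved that
\begin{equation}\label{serre}
(-1)^{h^0(N_f)}=\ep\prod_e(-1)^{(e^2-1)/8},
\end{equation}
where $e$ runs over the parts of all the $\rho^i$. Thus $\ep$ is the spin parity up to a constant sign.

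The pure mapping class group $\G$ of the base, which is the orbifold fundamental group of $\mathcal M_{h,r}$, permutes the covers and preserves $\ep$. Its orbits are the components of the Hurwitz space, and its image is the monodromy group of that space over $\mathcal M_{h,r}$.

Write $\rho(1)$ for the number of parts of $\rho$ equal to $1$, and define
$$
w(\rho)=\frac{\log\big(d/\max(1,\rho(1))\big)}{\log d},\qquad w=h+\sum_{i=1}^r w(\rho^i).
$$
For example, $w\ge h+r/2$ if each $\rho^i$ has at most $\sqrt d$ parts equal to $1$.

\begin{theorem}\label{main}
For every $A>0$ there are constants $w_0$ and $d_0$ with the following property. If $d\ge d_0$ and $w\ge w_0$, then for every type there are $\G$-orbits $O^+$ and $O^-$ of covers, with covering monodromy $A_d$ and lifting invariants $+1$ and $-1$, such that:
\begin{itemize}
\item[(a)] the proportion of covers in each of $O^+$ and $O^-$ is within $d^{-A}$ of $\frac12$;
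\item[(b)] the image of $\G$ in $\Sym(O^+)\times\Sym(O^-)$ contains $\Alt(O^+)\times\Alt(O^-)$.
\end{itemize}
\end{theorem}

Part (b) is the main assertion, and part (a) identifies the covers to which it applies. Outside a negligible set, the even permutations of the covers of either parity can all be realized, independently of each other, by deforming the base and the branch points. In the two corollaries we take $A=1$.

\begin{cor}\label{galois}
Let $h=0$, $d\ge d_0$ and $w\ge w_0$, and suppose that each $\rho^i$ has a repeated part. For a Zariski dense set of choices of branch points in $\P^1(\Q)$, all but a proportion $O(1/d)$ of the covers form two orbits of ${\rm Gal}(\overline\Q/\Q)$. Their sizes are $\frac12(H\pm H^{\rm spin})(1+O(1/d))$, and the Galois group induces at least the product of the two alternating groups on them.
\end{cor}

Let $p(Q,h)$ be the probability that a random Heegaard splitting of genus $h$, in the sense of \cite{DT}, gives a 3-manifold whose fundamental group surjects onto $Q$. Dunfield and Thurston proved that $p(A_d,h)\to1-1/e$ as $h\to\infty$ with $d\ge8$ fixed. We obtain this value as a lower bound in the other order of limits.

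\begin{cor}\label{heegaard}
For every fixed $h\ge w_0$, we have $\liminf_{d\to\infty}p(A_d,h)\ge1-1/e$.
\end{cor}

The monodromy of Hurwitz spaces was studied in low degree in \cite{EEHS}. The results closest to ours are those of Dunfield and Thurston \cite{DT} for unramified covers and of Roberts and Venkatesh \cite{RV} for covers of $\P^1$. They prove full monodromy for a fixed simple group, once the genus, or the number of branch points in each class, is large in terms of that group. The latter theorem builds on the Conway--Parker description of the components \cite{FV}; for 3-cycles the components were determined by Fried \cite{Fr}. In Theorem~\ref{main} the threshold is independent of the group, the branch points are ordered, and their profiles may all be different. In exchange, the theorem concerns almost all covers instead of all covers with monodromy $A_d$.

The proof starts from the fact that a high power of a Dehn twist sometimes changes a tuple by a single 3-cycle. Using powers of twists to move along centralizers is an idea familiar from \cite{Go,BGS}. An averaging argument shows that enough of these small changes are available to prescribe the monodromy over part of the base.

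Section 2 collects character estimates and describes the action of $\G$. Section 3 contains the averaging argument. We prove part (a) in Section 4 and part (b) in Section 5. Section 6 derives the corollaries and ends with a question. Throughout, $d$ is sufficiently large.

\section{Characters and moves}

We divide a tuple into pieces, show that a product of enough pieces is almost uniformly distributed, and list the operations on pieces that come from $\G$.

\subsection{Character estimates}

Write $w(\s)$ for the weight of the cycle type of $\s$. By M\"uller and Schlage-Puchta \cite[Theorem B]{MS}, there is an absolute constant $c>0$ such that
\begin{equation}\label{char}
|\chi(\s)|\le\chi(1)^{1-c\,w(\s)}
\end{equation}
for all $\s\in S_d$ and all irreducible characters $\chi$ of $S_d$. We take $c\le\frac12$.

The same bound holds for the irreducible characters of $G$. Only the two halves of a character with self-conjugate diagram need attention. Each takes half the value of that character, except on two classes where its absolute value is at most $d^{\sqrt d}$. Its degree grows exponentially in $d$ \cite[\S2]{LS}, so (\ref{char}) holds on these classes too.

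Nontrivial irreducible characters of $G$ have degree at least $d-1$. By Liebeck and Shalev \cite{LS}, their degrees satisfy
\begin{equation}\label{zeta}
\sum_{\chi\ne1}\chi(1)^{-1}\longrightarrow0\qquad(d\to\infty).
\end{equation}

\subsection{Pieces and blocks}

A \emph{piece} is a handle or a branch point. A handle has weight $1$; its \emph{states} are the pairs $(a,b)\in G^2$, with \emph{product} $[a,b]=aba^{-1}b^{-1}$. The $i$-th branch point has weight $w(\rho^i)$; its states are the elements $\s\in C_i$, with product $\s$. We may list the pieces in any order, since each order gives a presentation of the fundamental group of the punctured base.

A \emph{run} $R$ is a sequence of consecutive pieces. Its weight is the sum of their weights, and $p(R)$ is the ordered product of their products. A \emph{block} is a run with weight in $[3/c,\,3/c+1)$. Every piece has weight between $3/(d\log d)$ and $1$. Hence a block has at most $d^2$ pieces, and a run of weight at least $k(3/c+1)$ begins with $k$ blocks.

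\begin{lemma}\label{mix}
Let $R$ be a run of weight at least $3/c$, with independent uniform states. Then $|G|\,\Pr(p(R)=g)=1+o(1)$, uniformly in $R$ and $g\in G$. In particular, this number lies in $[\frac12,2]$.
\end{lemma}

\begin{proof}
By the Frobenius formula the number is $\sum_\chi\chi(1)\overline{\chi(g)}\prod_Pm_P(\chi)$. Here $m_P(\chi)=\chi(\s)/\chi(1)$ for a branch point and $m_P(\chi)=\chi(1)^{-2}$ for a handle. By (\ref{char}), the term of $\chi\ne1$ has absolute value at most $\chi(1)^{-1}$. Apply (\ref{zeta}).
\end{proof}

\subsection{Moves}

To each piece we attach one or two \emph{tails} $q$, each with a left action $t\mapsto E_t$ of $G$ on the states:
$$
\begin{array}{lll}
\text{branch point:}\quad&q=\s,&E_t\s=t\s t^{-1};\\
\text{handle:}&q=ba^{-1}b^{-1},\quad&E_t(a,b)=(a,tb);\\
\text{handle:}&q=b^{-1},&E_t(a,b)=(at^{-1},tbt^{-1}).
\end{array}
$$
In each case the product of the piece has the form $q'q$, and $E_t$ fixes $q'$ and conjugates $q$ by $t$. Any state can be taken to any other by at most two operations $E_t$.

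We use two kinds of substitution.
\begin{itemize}
\item An \emph{exchange} replaces adjacent runs $(R,R')$ by $(R',\,p(R')^{-1}R\,p(R'))$.
\item A \emph{twist} of a run $R$ with exponent $m$ conjugates its entries by $p(R)^m$. If $R$, possibly empty, immediately follows a piece with tail $q$, a twist of $(q,R)$ applies $E_t$ to that piece and conjugates $R$ by $t$, where $t=(q\,p(R))^m$.
\end{itemize}
A \emph{move} is a composite of these substitutions and their inverses that restores the order of the pieces. It is an automorphism of the free group on the entries which fixes the total product and the conjugacy class of each branch generator. By the Dehn--Nielsen--Baer theorem \cite[Chapter 8]{FM}, it is induced by an element of $\G$. A move \emph{in} a run $Z$ involves only the pieces of $Z$. It fixes $p(Z)$ and all entries outside $Z$.

\begin{lemma}\label{bend}
Let $R$ be a run and $v$ a word in the entries outside $R$. There is a move which, on every tuple with $p(R)=1$, conjugates $R$ by the value of $v$ and fixes all other entries.
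\end{lemma}

\begin{proof}
The tails of the other pieces generate the free group on the entries outside $R$, so we may assume that $v=q$ is a tail. Since $p(R)=1$, exchanges bring $R$ next to $q$ without changing any entry. Twist $(q,R)$ with exponent $1$, twist $(q,\emptyset)$ with exponent $-1$, and bring $R$ back.
\end{proof}

We call this move \emph{bending $R$ by $v$}.

\section{Prescribing part of the monodromy}

Let $Z$ be a run and $g\in G$. Let $Z_g$ be the set of states of $Z$ with product $g$, with the uniform measure $\Pr$. A subset of $Z_g$ is \emph{invariant} if all moves in $Z$ preserve it. We show that such a set is almost independent of the first pieces, even when their states are very unlikely ones.

\begin{lemma}\label{one}
For every $A>0$ there is a constant $W$ with the following property. If the pieces of $Z$ after the first have total weight at least $W$, then
$$
|\Pr(B\mid s)-\Pr(B\mid s')|\le d^{-A}
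$$
for every invariant $B\subset Z_g$ and all states $s,s'$ of the first piece.
\end{lemma}

\begin{proof}
Every element of $G$ is a product of at most $d$ three-cycles. It therefore suffices to prove the bound $d^{-A-2}$ when $s'=E_ts$ for a tail $q$ and a 3-cycle $t$.

Fix $k$ with $ck/4>A+5$. If $W$ is large, we can write
$$
Z=(P,U,V_1,V_1',\dots,V_k,V_k',R),
$$
where $P$ is the first piece, $U,V_i,V_i'$ are blocks, and $R$ has weight at least $3/c$. Let $u,v_i,v_i'$ be the products of these blocks, and put
$$
\eta=uv_1\cdots v_k.
$$
We first show that $B$ is almost independent of $\eta$.

Condition on the state $s$ of $P$. By Lemma~\ref{mix}, the law of $(u,v_1,v_1',\dots,v_k,v_k')$ has density at most $2^{2k+3}$ with respect to the uniform measure on $G^{2k+1}$. Write $\E_0$ for expectation in the latter measure. Let $S\subset G$ have density $\alpha>0$, and put $F=\alpha^{-1}1_S(\eta)-1$.

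The twists of the runs $V_iV_i'$ commute and define an action of $(\Z/d!)^k$. This action preserves $B$ and both measures. Let $\bar F$ be the average of $F$ over it. Then
\begin{equation}\label{avg}
\big|\E[1_BF\mid s]\big|^2=\big|\E[1_B\bar F\mid s]\big|^2\le2^{2k+3}\,\E_0[\bar F^2]=2^{2k+3}\,\E_0[F\bar F].
\end{equation}

The twists with exponents $e_i$ replace $v_i$ by $\hat v_i=\zeta_i^{e_i}v_i\zeta_i^{-e_i}$, where $\zeta_i=v_iv_i'$. They replace $\eta$ by $\eta\xi$, where
$$
\xi=v_k^{-1}\cdots v_1^{-1}\hat v_1\cdots\hat v_k.
$$
Under $\E_0$, the elements $\eta$, $v_i$ and $\zeta_i$ are independent and uniform. Take the $e_i$ independent and uniform as well. In an irreducible representation with character $\chi$, Schur's lemma shows that the mean of $v_i^{-1}\hat v_i$ is the scalar
$$
\kappa_\chi=\E\,\frac{|\chi(\zeta^e)|^2}{\chi(1)^2},\qquad\zeta\in G\text{ and }e\in\Z/d!\text{ uniform}.
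$$
Averaging successively over $i=1,\dots,k$, we find that the mean of $\xi$ is $\kappa_\chi^k$.

A given letter lies in a cycle of $\zeta$ of length $n$ with probability at most $2/d$, and $n$ divides $e$ with probability $1/n$. So $\zeta^e$ has at most $2(1+\log d)$ fixed points on average. Markov's inequality and (\ref{char}) give, for $\chi\ne1$,
$$
\kappa_\chi\le\frac{2(1+\log d)}{\sqrt d}+(d-1)^{-c}\le d^{-c/2}.
$$
Since $\E_0F=0$ and $\E_0F^2\le\alpha^{-1}$, Parseval's identity yields $\E_0[F\bar F]\le\alpha^{-1}d^{-ck/2}$. Put $\theta^2=2^{2k+3}\alpha^{-1}d^{-ck/2}$. Applying (\ref{avg}) to $B$ and to $Z_g$, we obtain
\begin{equation}\label{indep}
|\Pr(B\mid s,\ \eta\in S)-\Pr(B\mid s)|\le4\theta\qquad\text{if }\theta\le\tfrac12.
\end{equation}
The same holds with $s'$ in place of $s$.

Now choose $n\in[d-6,d-3]$ prime to $6$. Let $\Lambda$ be the set of products of $t$ with an $n$-cycle disjoint from $t$. Its density in $G$ is $\alpha\ge1/(3d^4)$. If $m\equiv1\pmod3$ and $n\mid m$, then $\lambda^m=t$ for every $\lambda\in\Lambda$.

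Consider the following move. Exchange the blocks $V_i'$ to the right of $V_k$, leaving the entries of $U,V_1,\dots,V_k$ unchanged. Twist $(q,UV_1\cdots V_k)$ with exponent $m$, and then apply the inverse exchanges. This move preserves the element $q\eta$, and it acts on $P$ by $E_t$ whenever $q\eta\in\Lambda$. So it maps the event $\{s,\ q\eta\in\Lambda\}$ bijectively onto $\{s',\ q\eta\in\Lambda\}$. As it preserves $B$,
$$
\Pr(B\mid s,\ q\eta\in\Lambda)=\Pr(B\mid s',\ q\eta\in\Lambda).
$$
Two applications of (\ref{indep}) give $|\Pr(B\mid s)-\Pr(B\mid s')|\le8\theta\le d^{-A-2}$.
\end{proof}

\begin{prop}\label{steer}
For every $A>0$ there is a constant $W(A)$ with the following property. Suppose that $Z$ consists of a run $R$ of at most $d^3$ pieces, followed by a run of weight at least $W(A)$. Then
$$
|\Pr(B\mid s)-\Pr(B)|\le d^{-A}
$$
for every invariant $B\subset Z_g$ and every state $s$ of $R$. In particular, for each $s$, all but a proportion $d^{-A}$ of the elements of $Z_g$ can be taken by a move in $Z$ to an element beginning with $s$.
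\end{prop}

\begin{proof}
Condition on the pieces of $R$ one at a time. At each stage $B$ defines an invariant set for the remaining run, with its prescribed product. By Lemma~\ref{one} with $A+3$ in place of $A$, each conditioning changes the probability by at most $d^{-A-3}$. For the last assertion, let $B$ be the set of elements that can be moved to begin with $s$, so that $\Pr(B\mid s)=1$.
\end{proof}

\section{The two orbits}

We prescribe a fixed state on the first few blocks and show that the lifting invariant then determines the orbit. The blocks will play the role of auxiliary branch points. We first allow any number of these, and then bound the number that is needed.

\subsection{Auxiliary letters}

If $d$ is odd, let $K$ be the set of permutations of cycle type $(d-2,1,1)$. If $d$ is even, use the cycle type $(d-2-n,n,1,1)$, where $n$ is the least odd prime not dividing $d-2$. Fix $x\in K$. Its centralizer in $S_d$ is generated by $x$ and a transposition. Hence $K$ is a single conjugacy class of $G$, it is closed under inversion, and the centralizer of $x$ in $G$ is $\langle x\rangle$. The elements of $K$ have odd order and weight at least $\frac12$.

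Let $Y$ be a run. A \emph{configuration} $(y;u)$ consists of a state $y$ of $Y$ and a word $u$ of even length with letters in $K$. We regard the letters as branch points following $Y$, and we call the length of $u$ the \emph{length} of the configuration. A \emph{step} is one of the following operations or its inverse:
\begin{itemize}
\item[(i)] the exchange of two adjacent letters;
\item[(ii)] the insertion of an adjacent pair $\ell,\ell^{-1}$ with $\ell\in K$;
\item[(iii)] a move in the run formed by $Y$ and the first letter.
\end{itemize}
Steps preserve the product in $G$ and its lift to $\tilde G$. The first lemma is a form of the Conway--Parker argument \cite{FV}.

\begin{lemma}\label{stable}
If two states $y,y'$ of $Y$ have the same product in $\tilde G$, then $(y;\emptyset)$ and $(y';\emptyset)$ are connected by steps.
\end{lemma}

\begin{proof}
Let $P$ be a piece of $Y$ with tail $q$, and let $t\in K$. Insert the pair $\ell,\ell^{-1}$ at the start of the word, with $\ell=q^{-1}tq$, and exchange $\ell$ to the left until it follows $P$. Twist $(q,\emptyset)$ with exponent $-1$, twist $(q,\ell)$ with exponent $1$, and return the letter to its place. This applies $E_{q\ell}E_{q^{-1}}=E_t$ to $P$ and does not affect earlier pieces. Since $K$ generates $G$, we can treat the pieces from left to right and reach a configuration $(y';u)$. The product of $u$ in $\tilde G$ is $1$.

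All words in $K$, modulo (i) and (ii), form a group $\hat G$ mapping onto $\tilde G$. By (i), conjugation in $\hat G$ acts on the generators through $G$, so $\hat G$ is a central extension of $G$. The generators are conjugate to each other and to their inverses. Hence a word of even length lies in the commutator subgroup $\hat G'$. This subgroup is a perfect central extension of $G$ mapping onto the universal central extension $\tilde G$, so $\hat G'\cong\tilde G$. Therefore $u=1$ in $\hat G$, and $u$ can be removed.
\end{proof}

\begin{lemma}\label{short}
There is an absolute constant $j$ such that every word of length $2j+2$ can be changed into a word of length $2j$ by steps {\rm(i)} and {\rm(ii)}, through words of length at most $4j+2$.
\end{lemma}

\begin{proof}
Take an integer $j\ge2W(1)$, and let $u$ have length $2j+2$. Consider a run $Z$ of $3j+2$ branch points of class $K$. Let $B\subset Z_1$ be the set of states that can be moved to begin with $(x,x^{-1})^{j+1}$. Proposition~\ref{steer} gives $\Pr(B\mid u)\ge1-2/d>0$.

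So there are words $z,z'$ of length $j$ and a move from $uz$ to $(x,x^{-1})^{j+1}z'$. A move among branch points is a braid, hence a composite of steps (i). Insert $j$ nested pairs to pass from $u$ to $uz\bar z$, where $\bar z$ is the inverse word. Apply the move and delete $j+1$ pairs. The result is $z'\bar z$.
\end{proof}

\begin{lemma}\label{bounded}
There is an absolute constant $N$ such that the connection in Lemma~\ref{stable} can be made through configurations of length at most $2N$.
\end{lemma}

\begin{proof}
Let $L$ be even and large in terms of $j$. We show that a connection through lengths at most $L+2$ can be replaced by one through lengths at most $L$. The lemma then follows by descent.

A \emph{window} is a string of $2j+2$ consecutive letters that does not include the first letter. For each possible content of a window, fix a shortening as in Lemma~\ref{short}. Let $\omega$ be a configuration of length at most $L+2$. For a family $\W$ of disjoint windows, let $\omega_\W$ be the result of shortening all of them. Call $\W$ \emph{admissible} if $|\W|\le j+1$ and $\omega_\W$ has length at most $L-2j$. Every family of $j+1$ disjoint windows is admissible.

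If two admissible families $\W,\W'$ are disjoint from each other, then $\omega_\W$ and $\omega_{\W'}$ are both connected to $\omega_{\W\cup\W'}$ within length $L$. Indeed, we can shorten the remaining windows one at a time, and each shortening raises the length temporarily by at most $2j$.

For any two admissible families there is a third which is disjoint from both. If $\omega$ has length at most $L-2j$, take the empty family. Otherwise the word is long enough to contain $j+1$ further windows. Hence the class $[\omega]$ of $\omega_\W$, under connection within length $L$, does not depend on the admissible family $\W$.

Suppose that $\omega$ and $\omega'$ differ by one step. If both have length at most $L-2j$, take $\W$ empty. Otherwise choose $j+1$ disjoint windows common to both and away from the place where the step occurs. In either case $\omega_\W$ and $\omega'_\W$ differ by the same step, so $[\omega]=[\omega']$. Thus $[\omega]$ is constant along the given connection. At its two ends the empty family is admissible.
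\end{proof}

\subsection{Standard tuples}\label{standard}

Cut the list of all pieces into four runs of weight at least $w/4-1$, and reorder them so that a run with the fewest states comes first. If $w_0$ is large, this run begins with a run
$$
T=(B_1,\dots,B_{2N},R_0,R_1),
$$
where the $B_i$ are blocks and each of $R_0,R_1$ consists of four blocks. Let $Y$ consist of all the pieces after $T$.

Choose generators $g_1,g_2$ of $G$. By Lemma~\ref{mix} there is a state $s$ of $T$ in which the $B_i$ have products $x,x^{-1},\dots,x,x^{-1}$, and the four blocks of each of $R_0,R_1$ have products $g_1,g_1^{-1},g_2,g_2^{-1}$. Fix such a state. We call the tuples $(s,y)\in X$ \emph{standard}. Their entries generate $G$.

\begin{prop}\label{two}
Two standard tuples with the same lifting invariant are related by a move.
\end{prop}

\begin{proof}
Let the tuples be $(s,y)$ and $(s,y')$. As $p(T)=1$, we may exchange $T$ past $Y$ without changing any entry. We follow a connection from $(y;\emptyset)$ to $(y';\emptyset)$ given by Lemma~\ref{bounded}.

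Represent a word $u$ by the blocks $B_i$, in some order, with products spelling $u$ followed by spare pairs $x,x^{-1}$. The state of each block will always be a $G$-conjugate of its original state. Steps (i) and (iii) are performed with blocks in place of letters. For step (ii), note that a pair of blocks with product $1$ can be exchanged past anything without changing entries. It can also be conjugated by any element of $G$, by bending it by a word in $R_0$. So a spare pair can be turned into any pair $\ell,\ell^{-1}$ at any position, and conversely.

At the end $Y$ has state $y'$, and the blocks again have products $x,x^{-1},\dots$, but they may have been permuted. Any two adjacent blocks now have inverse products. Exchanging them, and then bending the pair by an element that inverts $x$, swaps the blocks and preserves the list of products. We can therefore restore their order. Each block then differs from its original state by conjugation by an element of the centralizer $\langle x\rangle$, and a twist of that block undoes this.
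\end{proof}

\noindent
{\bf Proof of Theorem~\ref{main}(a):}
Apply Proposition~\ref{steer} to $X$, with $A+1$ in place of $A$. All but a proportion $d^{-A-1}$ of the tuples can be moved to standard tuples. By Proposition~\ref{two}, the standard tuples with $\ep=\pm1$ lie in one orbit $O^\pm$.

Let $s_1$ be a state of the first block with product $(12)(34)$, and let $s_2$ be its conjugate by $(13)(24)$. These two involutions commute, while their lifts to $\tilde G$ anticommute. So replacing $s_1$ by $s_2$ preserves the product and reverses $\ep$. This gives
$$
\Pr(\ep=1\mid s_1)+\Pr(\ep=1\mid s_2)=1.
$$
The set $\{\ep=1\}$ is invariant, so Proposition~\ref{steer} yields $|\Pr(\ep=1)-\frac12|\le d^{-A-1}$. Part (a) follows. The same proposition shows that each of $O^\pm$ contains at least a third of the standard tuples. \qed

\section{Full monodromy}

We prove that $\G$ acts primitively on each of the two orbits. We then show that its image is too large to be a primitive group other than the alternating or symmetric group.

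\subsection{Primitivity}

Let $\equiv$ be a $\G$-invariant equivalence relation on $O^+\cup O^-$. We use the same symbol for $G$-valued tuples representing these covers.

Put $k=\lceil6/c\rceil$. By Lemma~\ref{mix}, every element of $G$ is a product of $k$ elements of $K$. A \emph{nest} in a tuple is a run of $2k$ blocks
$$
(B_k,\dots,B_1,B_1',\dots,B_k')\qquad\text{with}\qquad p(B_i)=x,\quad p(B_i')=x^{-1}.
$$

\begin{lemma}\label{near}
Let $z\equiv z'$ be distinct tuples that agree on two disjoint runs $Z$ and $Z'$. Suppose that their entries on $Z$ generate $G$ and that $Z'$ contains four disjoint nests. Then the class of $z$ contains the whole orbit of $z$.
\end{lemma}

\begin{proof}
Let $\Delta\subset\G$ be the stabilizer of the class of $z$. It contains every element that fixes some member of this class. We show that $\Delta=\G$.

The pair $(z,z')$ maps the free group on the entries outside $Z'$ to $G\times G$. The image strictly contains the diagonal. As $G$ is simple, it is all of $G\times G$. So for every $g\in G$ there is a word outside $Z'$ with value $g$ in $z$ and value $1$ in $z'$.

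In a nest, each run $(B_i,\dots,B_i')$ has product $1$. Bending it by such a word fixes $z'$, so this move lies in $\Delta$. By bending for $i=k,\dots,1$ in turn, we can make the products $p(B_k),\dots,p(B_1)$ in $z$ arbitrary elements of $K$. Thus the class of $z$ contains tuples in which $p(B_k)\cdots p(B_1)$ is any given element of $G$, while the product of the nest and all entries outside it are unchanged.

A run corresponds to a subsurface of the base with one boundary component. Let $D$ be the subsurface of a nest, and $U\subset D$ that of its first half. Let $\delta$ be either $\partial U$, or the band sum of $\partial U$ with a simple closed curve outside $D$ along an arc that leaves $D$ directly. The monodromy of $\delta$ is conjugate to $p(B_k)\cdots p(B_1)\,g_0$, where $g_0$ is not affected by the bendings above. So some member of the class has trivial monodromy along $\delta$. The Dehn twist $T_\delta$ fixes that member, and hence $T_\delta\in\Delta$.

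For two pieces $P,P'$, let $\Sigma_{PP'}$ be the subsurface obtained by joining them with a band that passes on one fixed side of the pieces between them. The group $\G$ is generated by Dehn twists about curves in the $\Sigma_{PP'}$. This follows from Lickorish's generators for the handles and the Birman exact sequence for the branch points \cite[Chapter 4]{FM}.

Let $\gamma$ be such a curve. At least two of the four nests, with subsurfaces $D_1\supset U_1$ and $D_2\supset U_2$, lie in the connected complement of $\Sigma_{PP'}$. Joining $\gamma$, $\partial U_1$ and $\partial U_2$ by a tripod gives a four-holed sphere with these three curves among its boundary components. Its lantern relation \cite[Chapter 5]{FM} expresses $T_\gamma$ through six other Dehn twists. Each of the six curves is of the kind $\delta$ above, for $D_1$ or for $D_2$. Therefore $T_\gamma\in\Delta$.
\end{proof}

\begin{prop}\label{primitive}
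If $f\equiv f'$ are distinct covers in $O^+\cup O^-$, then the class of $f$ contains the whole orbit of $f$.
\end{prop}

\begin{proof}
Cut the list of pieces into four consecutive runs $Z^1,\dots,Z^4$ of weight at least $w/4-1$. Let $U$ be the first block of $Z^4$. Call a tuple \emph{typical} if:
\begin{itemize}
\item[(1)] its entries on $Z^1$ generate $G$, and so do its entries on $Z^3$;
\item[(2)] after a move in $Z^2$, this run begins with four nests;
\item[(3)] after a move in $Z^4$, the run $R=Z^3U$ has product $1$.
\end{itemize}
A proportion $1-o(1)$ of $X$ is typical. For (1), the products of two blocks have bounded joint density by Lemma~\ref{mix}, and almost all pairs generate $G$ by Dixon's theorem \cite{Di}. For (2) and (3), condition on the entries outside the run in question and apply Proposition~\ref{steer}.

All covers in $O^\pm$ are represented by equally many tuples of $X$. By part (a), more than half of the covers in each orbit therefore have a typical representative. A uniform element of the monodromy group sends each of $f,f'$ to a uniform element of its orbit. So, after applying one element of $\G$ to both, we may assume that they have typical representatives $z,z'$.

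Apply to both tuples the move (2) chosen for $z$ and the move (3) chosen for $z'$. These moves take place in disjoint runs. Now $z$ has four nests in $Z^2$, the run $R$ has product $1$ in $z'$, and (1) holds for both.

Suppose first that $p(R)\ne1$ in $z$. The twist of $R$ with exponent $1$ fixes $z'$, so it takes $z$ to a tuple $z''\equiv z$. This tuple agrees with $z$ outside $R$. It differs from $z$, because the entries on $Z^3$ generate a group with trivial center. Lemma~\ref{near} applies to $z$ and $z''$.

Suppose next that $p(R)=1$ in $z$. The two tuples define surjections $\phi,\phi'$ onto $G$ from the free group on the entries outside $R$. If their kernels differ, there is a word $v$ with $\phi'(v)=1$ and $\phi(v)\ne1$. Bending $R$ by $v$ fixes $z'$ and changes $z$, only on $R$. Lemma~\ref{near} applies as before.

If the kernels are equal, then $\phi$ and $\phi'$ differ by an element of $\Aut(G)=S_d$. After conjugating $z'$, the tuples $z$ and $z'$ themselves agree outside $R$. They are distinct because $f\ne f'$, and Lemma~\ref{near} applies to them.
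\end{proof}

\subsection{The order of the monodromy group}

We use two results from group theory. By Hall's lemma \cite{Ha}, $M$ surjections from a group onto $G$ with distinct kernels give a surjection onto $G^M$. It plays a similar role in \cite{Gi,DT,RV}. By Mar\'oti's theorem \cite{Ma}, a primitive group of degree $\nu$ that does not contain the alternating group has order less than $50\,\nu^{\sqrt\nu}$.

\medskip
\noindent
{\bf Proof of Theorem~\ref{main}(b):}
Let $O$ be one of $O^\pm$. By Proposition~\ref{primitive}, $\G$ acts primitively on $O$.

In the notation of Section~\ref{standard}, let $m$ be the number of states of $T$, and let $n$ be the number of states of $Y$ with product $1$. A block has at least $|G|$ states, so $m\ge2|G|$. By our choice of the order of the pieces, $Y$ has at least $m^3$ states. Lemma~\ref{mix} now gives
$$
n\ge\frac{m^3}{2|G|}\ge m^2,\qquad|O|\le|X|\le4mn\le4n^{3/2}.
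$$

There are $M\ge n/3$ standard tuples $(s,y)$ in $O$. They agree on $R_1$, whose entries generate $G$. So they define surjections with distinct kernels from the free group on the entries outside $R_0$. By Hall's lemma, a single word can take arbitrary prescribed values on these $M$ tuples.

Conjugating $R_0$ in these tuples by the elements of $G$ gives $M|G|$ distinct covers in $O$. The bendings of $R_0$ induce on them a group isomorphic to $G^M$. Hence the image of $\G$ in $\Sym(O)$ has order at least $|G|^{n/3}$. This exceeds $50|O|^{\sqrt{|O|}}$, whose logarithm is $O(n^{3/4}\log n)$. The image therefore contains $\Alt(O)$.

It remains to show that the two actions are independent. The commutator subgroup of the image of $\G$ in $\Sym(O^+)\times\Sym(O^-)$ lies in $\Alt(O^+)\times\Alt(O^-)$ and projects onto both factors. If it is not the whole product, then by Goursat's lemma it is the graph of an isomorphism between the factors. Such an isomorphism is induced by a unique bijection $\beta:O^+\to O^-$. Since $\G$ normalizes the graph, $\beta$ is $\G$-equivariant. The pairs $\{f,\beta(f)\}$ are then the classes of an invariant equivalence relation, contrary to Proposition~\ref{primitive}. \qed

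\section{Applications and a question}

\noindent
{\bf Proof of Corollary~\ref{galois}:}
There is only one type, so $X$ accounts for all the covers counted by $H$. By (\ref{serre}), the weighted numbers of covers with the two values of $\ep$ are $\frac12(H\pm H^{\rm spin})$, in some order. Part (a) gives the sizes of $O^\pm$.

Covers with monodromy $A_d$ have no automorphisms. They form a finite \'etale cover of $\mathcal M_{0,r}$ defined over $\Q$ (see \cite{FV,RV}). Its components $O^\pm$ are the only ones containing more than a third of the covers. Galois conjugation cannot interchange them, since it preserves $h^0(N_f)$. So each is defined over $\Q$, and the arithmetic monodromy group on their union contains $\Alt(O^+)\times\Alt(O^-)$ by part (b). As $\mathcal M_{0,r}$ is rational, Hilbert's irreducibility theorem realizes this group over a Zariski dense set of rational points. \qed

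\medskip
\noindent
{\bf Proof of Corollary~\ref{heegaard}:}
Take $r=0$ and fix a handlebody bounded by the base. Let $\mathcal H\subset O^+$ be the set of covers in $O^+$ that extend over it. We first show that $\mathcal H$ contains almost all the covers that extend.

All blocks now consist of the same number $k$ of handles. The mirror of a state $(a_1,b_1,\dots,a_k,b_k)$ is $(b_k,a_k,\dots,b_1,a_1)$, and it has the inverse product, even as a word. Choose the state $s$ of Section~\ref{standard} to consist of consecutive mirror pairs, and take all entries of $y$ equal to $1$. Then $(s,y)$ has $\ep=1$, so it lies in $O^+$; by part (a), this orbit does not depend on the choice of $s$.

This tuple factors through a surjection of the surface group onto the free group $F_h$, followed by a surjection $F_h\to G$ that kills at least two members of a basis. Every surjection of the surface group onto $F_h$ is induced by a handlebody \cite{LR}. Moreover, $\G$ is transitive on such handlebodies, and the stabilizer of one induces all outer automorphisms of $F_h$.

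Let $(g_1,\dots,g_h)\in G^h$ be any tuple in which $g_1,g_2$ generate $G$. Nielsen moves change the two trivial entries of our tuple to $g_1,g_2$, and then change the remaining entries to $g_3,\dots,g_h$. So the corresponding cover lies in $\mathcal H$. By Dixon's theorem, Lemma~\ref{mix} and part (a),
$$
|\mathcal H|\sim\frac{|G|^h}{d!}=\frac{|G|^{h-1}}2,\qquad
|O^+|\sim\frac{|G|^{2h-1}}{2\,d!}=\frac{|G|^{2h-2}}4.
$$

We may assume $h\ge3$, so $\G$ is perfect. By part (b), its image in $\Sym(O^+)$ is then $\Alt(O^+)$. A long random walk $\varphi$ in $\G$ becomes uniform in this group, so $\varphi\mathcal H$ becomes a uniform subset of $O^+$ of size $|\mathcal H|$. The number $|\mathcal H\cap\varphi\mathcal H|$ is hypergeometric with mean $|\mathcal H|^2/|O^+|\to1$, and it tends to the Poisson law of mean $1$. Each element of $\mathcal H\cap\varphi\mathcal H$ extends over both handlebodies of the splitting. It therefore gives a surjection from the fundamental group of the 3-manifold onto $A_d$. \qed

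\medskip

We have not computed $w_0$, and the method gives a large value. For $h>0$ we have treated only covers with monodromy inside $A_d$. Theorem~\ref{main} also leaves the exceptional covers unclassified. For other simple groups, Funar and Lochak \cite{FL} showed that a surface group of fixed genus can have infinitely many quotients fixed by the whole mapping class group. A description of all orbits may therefore be very different from the description of the large ones.

\begin{question}
For unramified covers, does Theorem~\ref{main} hold for every $h\ge2$, with $o(1)$ in place of $d^{-A}$?
\end{question}

\end{document}
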